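\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{No hidden invariants in 2d Galerkin-Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that energy and enstrophy are the only analytic conserved quantities of the Galerkin truncations of the 2d Euler equations on the square torus, for every sufficiently large cutoff $N$. In particular, every polynomial first integral, of any degree, is a polynomial in these two. The same holds on rectangular tori of transcendental aspect ratio. This confirms, in the analytic category, the assumption on which Kraichnan's absolute equilibrium ensembles rest. Following an idea of Bedrossian and Punshon-Smith, we treat wave vectors as complex variables in order to verify non-degeneracy conditions uniformly in $N$. We apply this to a) the differential Galois group of the linearization along an explicit complex solution and b) the three-wave resonances along that solution. No computer assistance is used.
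\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The statistical mechanics of ideal fluids begins with the Galerkin truncations of the Euler equations. These are volume preserving ODEs with a quadratic vector field, so every integrable, non-negative conserved quantity is the density of an equilibrium state \cite{Lee}. In two dimensions the truncation conserves energy and enstrophy, and the resulting ensembles are the basis of Kraichnan's picture of the inverse cascade and of condensation in the largest scales \cite{K67,K75,KM}. The theory assumes that there is no third invariant.

This assumption is not automatic. The untruncated equations conserve every moment of the vorticity, and Zeitlin's finite-mode models retain analogues of these moments \cite{Zeitlin}. Hald found special Galerkin truncations with additional constants of motion \cite{Hald}. For the usual truncations there is numerical evidence (see e.g.\ \cite{KO}), but to our knowledge no proof at large cutoff. The rigorous results we know of concern the PDE. They treat local conservation laws \cite{Olver,Serre,Shev} or invariants of all volume preserving diffeomorphisms \cite{EPT}; see also \cite[Problem 26]{KMS}. They do not apply to the truncated system, which is neither local nor invariant under diffeomorphisms.

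In their proof of chaos for the stochastic Galerkin-Navier-Stokes equations, Bedrossian and Punshon-Smith \cite{BPS} studied the banded matrices $H^k$ obtained by differentiating the nonlinearity in one Fourier mode. They showed that these matrices generate the special linear Lie algebra as soon as certain diagonal weights are distinct. The weights are piecewise rational in the wave vectors, with degree independent of $N$. Hence a coincidence on a large part of the lattice persists for complex wave vectors, where it can be excluded for all large $N$ at once.

In this paper we use this idea to show that there is no third analytic invariant. In \cite{BPS} the noise moves the solution in every direction, so that all the $H^k$ are available separately. Without noise they only occur in the combinations dictated by a solution. We therefore replace the algebra that they generate by the differential Galois algebra of the linearization along one solution. A distinctness condition shows that it contains many copies of $\mathfrak{sl}_4$. The remaining modes are reached through resonant interactions with these copies.

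\subsection{2d Galerkin-Euler equations}

Let $\Lambda=\{k\in\Z^2\setminus\{0\}:|k|_{\ell^\infty}\le N\}$. On the torus of aspect ratio $r>0$ put $|k|_r^2=k_1^2+r^2k_2^2$, and write $j\times k=j_1k_2-j_2k_1$. Up to a constant rescaling of time, the Fourier coefficients of the vorticity solve
\begin{equation}\label{eq:GE}
\dot w_\ell=\frac12\sum_{\substack{j,k\in\Lambda\\ j+k=\ell}}c_{j,k}w_jw_k,\qquad
c_{j,k}=(j\times k)\Big(\frac1{|k|_r^2}-\frac1{|j|_r^2}\Big),\qquad \ell\in\Lambda .
\end{equation}
This is the inviscid, unforced form of the system in \cite{BPS}. The energy and enstrophy are
\[
E=\frac12\sum_{k\in\Lambda}\frac{w_kw_{-k}}{|k|_r^2},\qquad Z=\frac12\sum_{k\in\Lambda}w_kw_{-k}.
\]
The real phase space is given by $w_{-k}=\overline{w_k}$. It is Zariski dense in $\C^\Lambda$, so for algebraic questions we regard all the $w_k$ as independent complex variables. Let $\mathcal L$ denote the derivative along \eqref{eq:GE}. A \emph{first integral} is a function $F$ with $\mathcal LF=0$.

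\subsection{Main results}

\begin{theorem}\label{thm:main}
There exists $N_0$ such that the following holds if $N\ge N_0$ and $r$ is either equal to $1$ or transcendental.
\begin{itemize}
\item[(i)] Every polynomial first integral of \eqref{eq:GE} is a polynomial in $E$ and $Z$.
\item[(ii)] Every rational first integral is a rational function of $E$ and $Z$. Every first integral $F$ which is meromorphic near $w=0$ satisfies $dF\wedge dE\wedge dZ=0$.
\item[(iii)] Every real analytic first integral on the real phase space is constant on each level set of $(E,Z)$.
\end{itemize}
\end{theorem}

The second part of the next statement is an algebraic form of the ergodic hypothesis.

\begin{corollary}\label{cor:main}
Under the same hypotheses, every real analytic invariant density is a function of $E$ and $Z$. For Lebesgue almost every real initial condition, the Zariski closure of the trajectory has codimension exactly two.
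\end{corollary}

The paper is organized as follows. Section \ref{sec:prelim} introduces a solution which is polynomial in time and along which the linearization splits into small blocks. Section \ref{sec:distinct} shows that most blocks carry their own $\mathfrak{sl}_4$ (Proposition \ref{prop:sl}). Section \ref{sec:suff} reduces Theorem \ref{thm:main} to two statements about the quadratic coupling between blocks (Propositions \ref{prop:J} and \ref{prop:0}), and puts the pieces together. These statements are proved in Sections \ref{sec:J} and \ref{sec:0}. Two technical lemmas are left to Appendices \ref{app:spec} and \ref{app:red}.

\subsection{Remarks}

\begin{remark}
We have not computed $N_0$. Some lower bound is needed: for $N=r=1$ the four corner modes are conserved, see \eqref{eq:eight}.
\end{remark}

\begin{remark}
We do not treat algebraic $r\ne1$. The proof does show that, for each $N\geq N_0$ and each degree, (i) can fail for only finitely many $r$.
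\end{remark}

\begin{remark}
The theorem says nothing about smooth or measurable invariants, and it does not imply ergodicity on the level sets of $(E,Z)$.
\end{remark}

\begin{remark}
Several of our tools are classical. The study of the leading term of a first integral along a complex solution is due to Ziglin \cite{Ziglin}, and the use of Galois groups of higher variational equations to Morales-Ruiz, Ramis and Sim\'o \cite{MRS}. The separation of simple factors is the Goursat--Kolchin--Ribet argument, see \cite{Katz}. Resonances with non-zero coupling have served as obstructions to first integrals since Poincar\'e \cite{Poincare}; for waves see \cite{ZS}. The eight-mode system \eqref{eq:eight} goes back to Lorenz \cite{Lorenz}.
\end{remark}

\section{Preliminaries: a polynomial solution and its linearization}\label{sec:prelim}

Unless stated otherwise, $r=1$. We call a quantity \emph{bounded} if it has a bound independent of $N$ and of the block under consideration.

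\subsection{Blocks}

Since $c_{j,k}$ is homogeneous of degree zero, we may replace $\Lambda$ by $N^{-1}\Lambda\subset[-1,1]^2$, and we do so. For real or complex $j$ write $|j|^2=j_1^2+j_2^2$ and
\[
D_j=1-|j|^{-2},\qquad\text{so that}\qquad c_{j,k}=(j\times k)(D_j-D_k).
\]
Let $V$ have the basis $(\delta_j)_{j\in\Lambda}$, with the convention $\delta_j=0$ for $j\notin\Lambda$, and set $q(\delta_j,\delta_k)=c_{j,k}\delta_{j+k}$. Then \eqref{eq:GE} reads $\dot w=\frac12q(w,w)$, and the matrices of \cite{BPS} are $H^k=q(\cdot,\delta_k)$.

For a class $J$ modulo $\Z^2$, let $V_J$ be the span of the modes in that class. We call these modes the \emph{nodes} of $J$. Clearly $q(V_J,V_{J'})\subset V_{J+J'}$. A class is \emph{interior} if neither coordinate is an integer, and is an \emph{edge} class if exactly one is. These have four and six nodes respectively.

The block $V_0$ is invariant under \eqref{eq:GE}. With $A_\pm=w_{\pm e_1}$, $B_\pm=w_{\pm e_2}$ and $C_{\pm\pm}=w_{(\pm1,\pm1)}$, the equations on it are $\dot C_{\pm\pm}=0$ and
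\begin{equation}\label{eq:eight}
\begin{aligned}
2\dot A_+&=C_{+-}B_+-C_{++}B_-, &\qquad 2\dot B_+&=C_{++}A_--C_{-+}A_+,\\
2\dot A_-&=C_{-+}B_--C_{--}B_+, & 2\dot B_-&=C_{--}A_+-C_{+-}A_- .
\end{aligned}
\end{equation}
Write $s=1-t$. For a parameter $\mu$, we have the solution $\gamma(t)$ whose non-zero modes are
\[
C_{++}=2,\qquad A_-=B_-=\mu,\qquad A_+=\mu s,\qquad B_+=\mu t .
\]
The linearization along $\gamma$ preserves every block. It is $\dot\xi=H\xi$, where
\begin{equation}\label{eq:H}
H=\mu T+K,\qquad T=\mathcal AD,\qquad \mathcal A\delta_j=\sum_{k=\pm e_1,\pm e_2}\alpha_k\,(j\times k)\,\delta_{j+k},\qquad K=2H^{(1,1)} .
\end{equation}
Here $D=\operatorname{diag}(D_j)$, $\alpha_{e_1}=s$, $\alpha_{e_2}=t$ and $\alpha_{-e_1}=\alpha_{-e_2}=1$. Color the nodes of each block as on a chessboard, and let the \emph{parity} $\varsigma$ act by $\pm1$ on the two colors. It anticommutes with $T$ and commutes with $K$.

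\subsection{Differential modules}

Let $\Bbbk$ be the algebraically closed field of complex Puiseux series in $1/\mu$, and let $\K=\Bbbk(t)$. A \emph{module} is a finite dimensional $\K$-vector space with a connection $\nabla$. Each $V_J$ is a module with $\nabla=\partial_t-H$. Elements of $\ker\nabla$ are called \emph{horizontal}. We use two standard facts \cite[Chapters 1--3]{vdPS}.
\begin{itemize}
\item[(F1)] The subquotients of tensor constructions on $V$ correspond, compatibly with tensor products and morphisms, to the representations of a linear algebraic group $G$ over $\Bbbk$, the Galois group. Horizontal elements correspond to invariant vectors. Since $H$ is polynomial and the affine line has no non-trivial unramified covers, $G$ is connected.
\item[(F2)] Every module has a formal fundamental matrix $\hat F\,t^Le^{Q}$ at $t=\infty$, where $\hat F$ is a Laurent series in some $t^{-1/n}$, $L$ is constant, and $Q$ is diagonal and polynomial in $t^{1/n}$. If the matrix of the system is $t^{1/2}L_0+t^{-1/2}L_1+t^{-1}L_2$ and $L_0$ has distinct eigenvalues, then a change of basis over $\Bbbk[[t^{-1/2}]]$ replaces $L_0,L_1,L_2$ by their diagonal parts in an eigenbasis of $L_0$.
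\end{itemize}
The linearization of \eqref{eq:eight} along $\gamma$ is strictly triangular. Thus all its solutions are polynomial, and $G$ acts trivially on $V_0$.

We also pass to the limit $\mu\to\infty$, in algebraic form. Give $\Bbbk$ its non-archimedean absolute value, with $\|\mu\|>1$. Extend it to $\Bbbk[t]$ by taking the largest coefficient, and multiplicatively to $\K$. Then $\|\dot f\|\le\|f\|$. If $\|f\|\le1$, setting $1/\mu=0$ gives the \emph{reduction} $\bar f\in\C(t)$.

\begin{lemma}\label{lem:spectrum}
Every subquotient $M$ of a tensor construction on $V$ has a basis in which its matrix is $\mu T_M$ with $\|T_M\|\le1$. The eigenvalues of $\bar T_M$, counted with multiplicity as algebraic functions of $t$, depend only on $M$. They are among the eigenvalues of any module of which $M$ is a subquotient.
\end{lemma}

\begin{proof}
The standard basis spans a lattice over the valuation ring of $\K$ which is stable under $\mu^{-1}\nabla$. Intersection and projection give stable lattices in submodules and quotients, and in adapted bases the matrix is block triangular. A change of basis in one lattice conjugates $\bar T_M$. Any two lattices have bases $(b_i)$ and $(c_ib_i)$ with $c_i\in\Bbbk$, and in these bases the two matrices are conjugate.
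\end{proof}

\section{A distinctness condition for the blocks}\label{sec:distinct}

\subsection{The matrices}

Represent an interior class by $\theta=(x,y)\in(0,1)^2$. Put $\tx=x-1$ and $\ty=y-1$, and number the nodes $(\tx,\ty),(x,\ty),(\tx,y),(x,y)$ by $1,2,3,4$. With $E_{ij}$ the elementary matrices,
\[
T_\theta=\begin{pmatrix}0&\ty&-\tx&0\\-\ty s&0&0&-x\\ \tx t&0&0&y\\0&xt&-ys&0\end{pmatrix}D,\qquad K_\theta=(x-y)(2D_1-1)E_{41}.
\]
Set
\[
X=x\tx,\quad Y=y\ty,\quad d=D_1D_2D_3D_4,\quad a=x\ty D_2+\tx yD_3,\quad b=\tx\ty D_1+xyD_4 .
\]
On the nodes $\{1,4\}$ and $\{2,3\}$ respectively, $T_\theta^2$ is
\begin{equation}\label{eq:T2}
\begin{gathered}
\begin{pmatrix}-D_1(\ty^2D_2s+\tx^2D_3t)&-D_4a\\-D_1a\,st&-D_4(y^2D_3s+x^2D_2t)\end{pmatrix},\\
\begin{pmatrix}-D_2(\ty^2D_1s+x^2D_4t)&D_3b\,s\\D_2b\,t&-D_3(y^2D_4s+\tx^2D_1t)\end{pmatrix}.
\end{gathered}
\end{equation}
These two matrices have the same trace $\tau$ and the same determinant. The characteristic polynomial of $T_\theta$ is
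\[
\chi_\theta=\lambda^4-\tau\lambda^2+d\,(Ys-Xt)^2 .
\]
Let $\Delta=\tau^2-4d(Ys-Xt)^2$, let $u^2$ be the coefficient of $t^2$ in $\Delta$, and let $t_*=Y/(X+Y)$ be the zero of $Ys-Xt$. The polynomial $\chi_\theta$ is unchanged if $\theta$ is replaced by one of its \emph{reflections}
\[
\theta_1=(1-x,y),\qquad\theta_2=(x,1-y),\qquad\theta_3=(1-x,1-y).
\]
Note that $\theta_3$ is the class $-\theta$.

Next consider the edge class $(0,y)$; the class $(y,0)$ is symmetric. In the row of height $z\in\{y,\ty\}$ put $\delta_z^\pm=\delta_{(-1,z)}\pm s\delta_{(1,z)}$. By \eqref{eq:H}, $T$ is tridiagonal with zero diagonal on each of the triples
\[
(\delta_{(0,y)},\delta^-_y,\delta^+_{\ty})\qquad\text{and}\qquad(\delta_{(0,\ty)},\delta^-_{\ty},\delta^+_y).
\]
Its eigenvalues there are $0,\pm\lambda_y$ and $0,\pm\lambda_{\ty}$, where
\begin{equation}\label{eq:edge}
\lambda_z^2=\frac{2z^2(1-z^2)}{1+z^2}\,s-\frac{y^2\ty^2}{(1+y^2)(1+\ty^2)}\,t .
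\end{equation}
The two null vectors have opposite parity.

The following lemma is proved in Appendix \ref{app:spec}. In it $J$ ranges over all real classes, so that $N$ plays no role.

\begin{lemma}\label{lem:spec}
For $\theta$ outside a fixed algebraic curve, the following hold.
\begin{itemize}
\item[(a)] If $J$ is interior and $\chi_J=\chi_\theta$, then $J\in\{\theta,\theta_1,\theta_2,\theta_3\}$.
\item[(b)] If $\pm\lambda_1,\pm\lambda_2$ are the eigenvalues of $T_\theta$, there is no edge class $J$ for which both $\lambda_1+\lambda_2$ and $\lambda_1-\lambda_2$ are differences of eigenvalues of $T_J$.
\end{itemize}
\end{lemma}

\subsection{Exponents at infinity}

To distinguish $\theta$ from its reflections we use the exponents of the formal solutions. Let $h=\operatorname{diag}(-1,0,0,1)$. After the change of basis $t^{h/2}$, the matrix $H$ on $V_\theta$ takes the form in (F2), with
\[
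L_0=\mu T_\infty,\qquad L_2=K-h/2,
\]
where $T_\infty$ is $T_\theta$ evaluated at $(s,t)=(-1,1)$. Suppose $d\,u\ne0$. Then the eigenvalues $\pm\kappa_1,\pm\kappa_2$ of $T_\infty$ are distinct, and we may take $u=\kappa_1^2-\kappa_2^2$. There are four formal solutions $e^{Q_\kappa}t^{\sigma_\kappa}\hat\xi_\kappa$, where $\hat\xi_\kappa$ is a Laurent series in $t^{-1/2}$ and
\[
Q_\kappa=-Q_{-\kappa}=\tfrac23\mu\kappa t^{3/2}+O(t^{1/2}).
\]
Parity gives $\sigma_\kappa=\sigma_{-\kappa}$. The projection onto the eigenvalues $\pm\kappa_1$ is $(T_\infty^2-\kappa_2^2)/u$. Hence
\begin{equation}\label{eq:sigma}
2\sigma_{\pm\kappa_1}=-2\sigma_{\pm\kappa_2}=\nu/u,\qquad \nu=\tr\big(T_\infty^2(K-h/2)\big).
\end{equation}
By \eqref{eq:T2},
\[
\nu=-(x-y)(2D_1-1)D_4\,a+\tfrac12D_1(\ty^2D_2-\tx^2D_3)-\tfrac12D_4(y^2D_3-x^2D_2).
\]
Passing to $\theta_3$ exchanges $D_1$ with $D_4$ and $D_2$ with $D_3$, and it fixes $a$. Therefore
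\begin{equation}\label{eq:Gamma}
\nu(\theta)+\nu(\theta_3)=2\Gamma,\qquad\Gamma:=\tfrac12(x-y)(D_4-D_1)\,a .
\end{equation}
All these quantities are rational in $\theta\in\C^2$. As $\theta\to\infty$ in a generic direction,
\begin{equation}\label{eq:asymp}
\tau\sim-2(y^2s+x^2t),\quad\Delta\sim16x^2y^2st,\quad\nu\sim-2xy(x-y),\quad\Gamma\sim\frac{2xy(x^2-y^2)}{(x^2+y^2)^2}.
\end{equation}
Consider the seven algebraic functions
\begin{equation}\label{eq:seven}
2\nu(\theta)/u,\qquad\big(\nu(\theta)\pm\nu(\theta_i)\big)/u,\quad i=1,2,3 .
\end{equation}
By \eqref{eq:asymp}, six of them grow linearly at infinity. The seventh is $2\Gamma/u$, which is non-zero and tends to zero. So none of them is constant.

\begin{definition}[Distinct]
We call $\theta\in(0,1)^2$ \emph{distinct} if it lies off the curve of Lemma \ref{lem:spec}, the numbers $d$, $a$, $u$, $\tau(t_*)$ are non-zero, and none of the numbers \eqref{eq:seven} is an integer. A \emph{distinct pair for $J$} is a pair of unequal classes $\theta,\theta'$ of $\Lambda$, both distinct in this sense, with $\theta+\theta'=J$.
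\end{definition}

The next lemma allows us to pass from the lattice to complex wave vectors. It has the role of the polynomial interpolation lemma of \cite{BPS}. For each $J$ choose a representative $c\in[-\frac12,\frac12]^2$, and call $(0,1)^2\cap(c+(0,1)^2)$ the \emph{cell} of $J$.

\begin{lemma}\label{lem:lattice}
Given $n$, the following holds for all large $N$ and all $J$. The points $\theta$ in the cell of $J$ for which $(\theta,J-\theta)$ is a distinct pair do not all lie on a complex curve of degree at most $n$.
\end{lemma}

\begin{proof}
The points of $[0,1]^2$ which are not distinct form a compact null set, independent of $N$. This set contains $o(N^2)$ points of $N^{-1}\Z^2$. The cell contains at least $(N/2-1)^2$ such points, and a curve of degree $n$ contains at most $nN$ of those in $(0,1)^2$.
\end{proof}

\subsection{Special linear factors}

\begin{proposition}\label{prop:sl}
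If $\theta$ is distinct, the Lie algebra of $G$ has a subalgebra $\mathfrak s_\theta$ which acts as $\mathfrak{sl}_4$ on $V_\theta$ and trivially on every other block.
\end{proposition}

\begin{proof}
A submodule of $V_\theta$ is formally spanned by a set of formal solutions which is closed under $t^{1/2}\mapsto-t^{1/2}$. If it is proper and non-zero, this set is $\pm\kappa_1$ or $\pm\kappa_2$. The wedge product of these two solutions is $t^{\pm\nu/u}$ times a Laurent series in $t^{-1/2}$. On the other hand, there are no finite singularities, so it is a polynomial vector times the exponential of a polynomial. This forces $2\nu/u\in\Z$, which is excluded. Thus $V_\theta$ is irreducible.

An isomorphism between two modules matches the formal solutions with the same $Q_\kappa$, and their exponents agree modulo $\frac12\Z$. By \eqref{eq:sigma} and \eqref{eq:seven}, $V_\theta$ is therefore not isomorphic to $V_\theta^*$, nor to any $V_{\theta_i}$ or $V_{\theta_i}^*$. The image of $G$ on $V_\theta$ is connected and irreducible, and lies in $SL_4$ since $\tr H=0$. The proper subgroups of this kind are $Sp_4$, $SO_4$ and $\operatorname{Sym}^3SL_2$, which are self-dual. Hence the image is $SL_4$.

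Let $\mathfrak s_\theta$ be the simple factor of a Levi subalgebra which maps onto $\mathfrak{sl}_4$. Suppose that it acts non-trivially on another block $V_J$, and hence on a composition factor $M$ of $V_J$. Then $J\neq0$ and $\dim M\le6$. So $M\cong M_0\otimes M_1$, where $M_0$ is one of $V_\theta,V_\theta^*,\Lambda^2V_\theta$ and $M_1$ has rank one.

If $J$ is interior, then $M=V_J$. Taking determinants and using the connectedness of $G$, we see that $M_1$ is trivial. Lemma \ref{lem:spectrum} gives $\chi_J=\chi_\theta$, so $J$ is a reflection of $\theta$. This was excluded above.

If $J$ is an edge class, note that $\lambda_1\pm\lambda_2$ are differences of eigenvalues of each possible $M_0$. Tensoring with $M_1$ does not change differences. This contradicts Lemmas \ref{lem:spectrum} and \ref{lem:spec}(b).
\end{proof}

\section{A sufficient condition for non-integrability}\label{sec:suff}

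Let $(\theta,\theta')$ be a distinct pair for $J$. Put $W=V_\theta\otimes V_{\theta'}$, and regard $q$ as a linear map $W\to V_J$. By Proposition \ref{prop:sl},
\begin{equation}\label{eq:nomorph}
\text{there is no non-zero morphism from $W$ to a module on which $\mathfrak s_\theta$ acts trivially.}
\end{equation}
We say that $q$ is \emph{exact} on a submodule $U\subset V_J^*$ if, for every distinct pair for $J$, there is a $\K$-linear map $R:U\to W^*$ with
\begin{equation}\label{eq:exact}
\nabla(R\eta)-R(\nabla\eta)+\eta\circ q=0,\qquad\eta\in U .
\end{equation}
By \eqref{eq:nomorph}, $R$ is unique. The maps for two submodules thus agree on their intersection, and there is a largest submodule $U_J$ on which $q$ is exact. The rest of the paper is devoted to the following two statements.

\begin{proposition}\label{prop:J}
For $N$ large, $U_J=0$ for every $J\ne0$.
\end{proposition}

\begin{proposition}\label{prop:0}
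For $N$ large, every horizontal $\eta\in U_0$ with $\eta(\dot\gamma)=0$ is a $\Bbbk$-linear combination of $dE$ and $dZ$, evaluated along $\gamma$.
\end{proposition}

We first explain why they suffice. Let $F\in\Bbbk[w]$ be a first integral. Write $F(\gamma(t)+\xi)=\sum_mF_m(t,\xi)$, with $F_m$ homogeneous of degree $m$ in $\xi$. On such polynomials the connection is $\nabla=\partial_t+\partial_{H\xi}$. Expanding $\mathcal LF=0$ gives
\begin{equation}\label{eq:taylor}
\nabla F_m+\tfrac12\partial_{q(\xi,\xi)}F_{m-1}=0,\qquad\partial_{\dot\gamma}F_m=\partial_tF_{m-1}.
\end{equation}

\begin{lemma}\label{lem:lead}
Let $P=F_m$ be the first non-zero term, with $m\ge1$. For each $J$, the covectors on $V_J$ obtained by differentiating $P$ span a submodule of $U_J$. For $J=0$ they annihilate $\dot\gamma$.
\end{lemma}

\begin{proof}
By \eqref{eq:taylor}, $P$ is horizontal and $\partial_{\dot\gamma}P=0$. Since $\mathfrak{sl}_4$ has no non-constant invariant polynomial on $\Bbbk^4$, Proposition \ref{prop:sl} shows that $P$ does not depend on any distinct block. Let $M$ be the module of homogeneous polynomials of degree $m-1$ in the other blocks. Then $\pi:V_J\to M$, $\pi(v)=\partial_vP$, is a morphism.

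Fix a distinct pair for $J$, and let $R:W\to M$ be the part of $F_{m+1}$ which is linear in $\xi_\theta$, linear in $\xi_{\theta'}$, and independent of the other distinct blocks. Then \eqref{eq:taylor} gives $\nabla R+\pi\circ q=0$. Modulo the image of $\pi$, the map $R$ is a morphism, so it vanishes by \eqref{eq:nomorph}. Hence $R$ takes values in the image of $\pi$. Its transpose satisfies \eqref{eq:exact} on $(\ker\pi)^\perp$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}]
Let $r=1$, and let $F$ be a polynomial first integral. Every submodule of $V_0^*$ is spanned by horizontal covectors. Thus Lemma \ref{lem:lead} and Propositions \ref{prop:J} and \ref{prop:0} show that the first non-zero term $P$ of $F$ is a polynomial in $dE(\xi)$ and $dZ(\xi)$. Its coefficients lie in $\Bbbk$, because $P$ is horizontal. Subtracting the same polynomial in $E-E(\gamma)$ and $Z-Z(\gamma)$ gives a first integral of higher order along $\gamma$. By iteration, $dF\wedge dE\wedge dZ$ vanishes to infinite order along $\gamma$. Hence it is zero.

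Choose $j,k\in\Lambda$ of different lengths, and let $w'$ denote all the variables except $w_j,w_k$. The map $(w_j,w_k)\mapsto(E,Z)$ is affine, with determinant a non-zero multiple of $w_{-j}w_{-k}$. So $(E,Z,w')$ are birational coordinates, and $F$ is a rational function of $E$ and $Z$. Setting $w_{-j}=w_{-k}=1$ and the rest of $w'$ to zero shows that this function is a polynomial. This is (i) for $r=1$.

On homogeneous polynomials of a given degree, $\mathcal L$ is a matrix with entries in $\mathbb Q(r)$. Its rank at $r=1$ is at most its rank at any transcendental $r$, and its kernel always contains the monomials in $E,Z$ of that degree. This gives (i) for transcendental $r$.

Let $F'/F''$ be a rational first integral in lowest terms. Then $\mathcal LF'=\kappa F'$ and $\mathcal LF''=\kappa F''$, where $\kappa$ is a polynomial of degree at most one. Since $\mathcal L$ raises degrees, $\kappa$ has no constant term. Give $w_k$ the weight $\beta\cdot k$; then $\mathcal L$ preserves weights. If $\kappa\ne0$, we can choose $\beta$ so that $\kappa$ has a term of positive weight. Then $\kappa F'$ has larger top weight than $\mathcal LF'$, which is absurd. So $\kappa=0$, and (i) applies to $F'$ and $F''$. If $F$ is meromorphic near $0$, each coefficient of the Laurent series of $F(\eps w)$ in $\eps$ is a rational first integral. This proves (ii).

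If $F$ is real analytic, its Taylor terms at $0$ are polynomials in $E,Z$. So if $w$ and $\hat w$ have the same energy and enstrophy, $F(\eps w)=F(\eps\hat w)$ for small $\eps$, and by analyticity for $\eps=1$. This proves (iii). It also proves the first claim of the corollary, because \eqref{eq:GE} preserves volume.

Finally, different monomials in $w'$ are linearly independent over $\C(E,Z)$, which by (ii) is the field of constants of $\mathcal L$. So the Wronskian with respect to $\mathcal L$ of any finite set of them is a non-zero polynomial. Almost every initial condition avoids the zeros of all these Wronskians. Along its trajectory the $|\Lambda|-2$ functions $w'(t)$ are algebraically independent.
\end{proof}

\section{Verifying non-exactness: three-wave resonances}\label{sec:J}

In this section we prove Proposition \ref{prop:J}. Suppose that $J\ne0$ and $U=U_J\ne0$. The two coordinates play symmetric roles, so we may assume that the representative $c$ of $J$ has $c_2\ne0$.

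\subsection{The resonance condition}

Let $p$ be the Pl\"ucker vector of $U$, normalized to be a polynomial without zeros and with $\|p\|=1$. Wherever $\bar p(t_0)\ne0$, it defines a subspace $\bar U(t_0)$ of complex covectors. The next lemma is proved in Appendix \ref{app:red}.

\begin{lemma}\label{lem:red}
There are a non-zero left eigenvector $\eta(t)$ of $T_J(t)$ with eigenvalue $\lambda(t)$, both algebraic of bounded degree, and a set $\Sigma\subset\C$ of bounded cardinality, such that $\bar p(t_0)\ne0$ and $\eta(t_0)\in\bar U(t_0)$ for all $t_0\notin\Sigma$.
\end{lemma}

Write $T_W=T_\theta\otimes1+1\otimes T_{\theta'}$.

\begin{lemma}\label{lem:res}
Let $(\theta,\theta')$ be a distinct pair for $J$. Suppose that $T_W$ and $T_J$ have no common eigenvalue as algebraic functions of $t$. Then for all $t_0\notin\Sigma$,
\begin{equation}\label{eq:res}
\eta(t_0)\circ q=0\quad\text{on}\quad\ker\big(T_W(t_0)-\lambda(t_0)\big).
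\end{equation}
\end{lemma}

\begin{proof}
Choose a Pl\"ucker coordinate with $\bar p_I(t_0)\ne0$. The corresponding echelon basis of $U$ forms the rows of a matrix $\pi$, whose entries are $\pm p_{I'}/p_I$. We have $\dot\pi+\pi H=\mu T_U\pi$ with $\|T_U\|\le1$, and $\bar T_U\bar\pi=\bar\pi T_J$. In this basis \eqref{eq:exact} reads
\[
\dot R+R(\mu T_W+K_W)-\mu T_UR+\pi q=0 .
\]
The poles of $R$ lie among the singular points of this equation, so its denominator divides a power of $p_I$. If $\|\mu R\|>1$, normalizing and reducing $R$ would give a non-zero map intertwining $T_W$ with $\bar T_U$, contrary to the hypothesis. Hence $\mu R$ has a reduction $R_0$, which is regular at $t_0$, and
\[
R_0T_W-\bar T_UR_0+\bar\pi q=0 .
\]
Write $\eta(t_0)=\beta\bar\pi(t_0)$. Then $\beta\bar T_U=\lambda\beta$ at $t_0$. Multiplying the last identity on the left by $\beta$ gives \eqref{eq:res}.
\end{proof}

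\subsection{Complex wave vectors}

For $\theta$ in the cell of $J$, the nodes of $\theta$ are $\theta-\{0,1\}^2$ and those of $\theta'$ are $c-\theta+\{0,1\}^2$. With these labels $T_W$ and $q$ are rational functions of $\theta$ of bounded degree. We now let $\theta\in\C^2$, and test \eqref{eq:res} near points where both blocks have a pole.

Choose a node $j$ of $\theta$ and a node $j'$ of $\theta'$. Let $\mathcal K=\{\eps_1e_1,\eps_2e_2\}$ and $\mathcal K'=\{\eps'_1e_1,\eps'_2e_2\}$ be the steps from these nodes to their neighbors, with signs $\eps_i,\eps_i'$. The sum
\[
\ell=j+j'=c-\tfrac12(\eps+\eps')
\]
is a fixed real vector, not in $\Z^2$. Let $\theta_\circ$ be the point at which
\[
j=\tfrac12(\ell+i\ell^\perp),\qquad j'=\tfrac12(\ell-i\ell^\perp),\qquad\ell^\perp=(-\ell_2,\ell_1).
\]
There $|j|^2$ and $|j'|^2$ vanish, and they are local coordinates because $j\times j'=-\frac i2|\ell|^2\ne0$. For $m\in\Z^2\setminus\{0\}$ we have $|j+m|^2=(\ell+m)\cdot m+i\,\ell^\perp\cdot m\ne0$, and likewise for $j'$. So $D$ is finite at all the other nodes.

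By \eqref{eq:T2}, as $\theta\to\theta_\circ$,
\[
\tau/D_j\to\Omega:=j_1^2\big(sD_{j+\eps_1e_1}-tD_{j+\eps_2e_2}\big),\qquad\Delta/D_j^2\to\Omega^2 .
\]
The same holds for $\theta'$, with a function $\Omega'$. Put $\zeta_\pm=\ell_1\pm i\ell_2$. The zeros of $\Omega$ and $\Omega'$ are at $t/s=\rho$ and $t/s=\rho'$, where
\[
\rho=\frac{\zeta_--i\eps_2}{\zeta_-+\eps_1},\qquad\rho'=\frac{\zeta_++i\eps_2'}{\zeta_++\eps_1'} .
\]
We use two kinds of choices, for both of which $\rho\ne\rho'$.
\begin{itemize}
\item[(I)] $\eps'=-\eps$. Here $\rho=\rho'$ would mean $\eps_1\ell_1-\eps_2\ell_2=i\eps_1\eps_2$, which is impossible.
\item[(II)] $\eps'=(\eps_1,-\eps_2)$. Here $\rho$ and $\rho'$ are the values of one M\"obius map at $\zeta_-$ and $\zeta_+$. They differ because $\ell_2=c_2\ne0$.
\end{itemize}

\begin{lemma}\label{lem:nonres}
For $\theta$ outside a curve of bounded degree, $T_W$ and $T_J$ have no common eigenvalue.
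\end{lemma}

\begin{proof}
The resultant of the characteristic polynomials has bounded degree, so it suffices to treat generic $\theta$ near a point $\theta_\circ$ of type (I). By \eqref{eq:asymp}, $\Delta$ has two simple zeros for generic $\theta$. The eigenvalues of $T_\theta$ are
\[
\tfrac12\big(\pm\sqrt{\tau+2\delta}\pm\sqrt{\tau-2\delta}\big),\qquad\delta=\sqrt d\,(Ys-Xt),
\]
so each of them ramifies at both zeros. These zeros are near $t/s=\rho$, whereas the branch points for $\theta'$ are near $t/s=\rho'$. Thus every eigenvalue of $T_W$ ramifies at them too. Neither zero is constant in $\theta$, since $\rho$ varies along the line $|j|^2=0$. So generically they are not branch points for $T_J$.
\end{proof}

\begin{lemma}\label{lem:vectors}
For $N$ large and every choice of type (I) or (II), the covector $\eta(t)$ annihilates both vectors
\begin{equation}\label{eq:v}
v_\pm=\sum_{k\in\mathcal K}\alpha_k\big(1+\ell\cdot k\pm i\,\ell\times k\big)\delta_{\ell+k}
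+\sum_{k\in\mathcal K'}\alpha_k\big(-1-\ell\cdot k\pm i\,\ell\times k\big)\delta_{\ell+k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ vary in a small disc on which $\Omega\Omega'\ne0$ and $\eta,\lambda$ are holomorphic. Near $\theta_\circ$, the matrix $T_\theta$ has a pair of large eigenvalues $\pm\omega$. The equation $\chi_\theta=0$ shows that $\omega^{-2}$ is holomorphic and asymptotic to $-|j|^2/\Omega$. The same holds for $T_{\theta'}$ and $\pm\omega'$. So $\omega^{-2}$ and $\omega'^{-2}$ are local coordinates, and for each large $\omega$ the condition
\[
\omega+\omega'=\lambda(t)
\]
defines a point $\theta(\omega,t)$. The pairs $(\theta(\omega,t),t)$ are Zariski dense in an irreducible component $\mathcal S$ of the surface $\det(T_W-\lambda)=0$, taken over the curve on which $\eta$ and $\lambda$ are defined. As $\omega\to\infty$ we have $|j'|^2/|j|^2\to\Omega'/\Omega$, and this limit depends on $t$ because $\rho\ne\rho'$. Hence $\mathcal S$ dominates both the $\theta$-plane and the $t$-line.

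The subset of $\mathcal S$ on which \eqref{eq:res} holds is constructible, and by elimination it is described by polynomials of bounded degree. Suppose that it is not Zariski dense. Then, for all $\theta$ outside a curve of bounded degree, there is a point $(\theta,t_0)\in\mathcal S$ with $t_0\notin\Sigma$ at which \eqref{eq:res} fails. For large $N$ this contradicts Lemmas \ref{lem:lattice}, \ref{lem:res} and \ref{lem:nonres}. Therefore $\eta\,q(\xi,\xi')=0$, where $\xi,\xi'$ are the eigenvectors for $\omega,\omega'$ at $\theta(\omega,t)$.

Normalize them by $D_j\xi_j=\omega$ and $D_{j'}\xi'_{j'}=\omega'$. As $\omega\to\infty$, the equations $\mathcal AD\xi=\omega\xi$ and $\mathcal AD\xi'=\omega'\xi'$ give
\[
\xi\to\mathcal A\delta_j,\qquad D\xi/\omega\to\delta_j,\qquad\xi'\to\mathcal A\delta_{j'},\qquad D\xi'/\omega\to-\delta_{j'} .
\]
Since $c_{n,n'}=(n\times n')(D_n-D_{n'})$, it follows that
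\[
\frac{q(\xi,\xi')}\omega\to\sum_{k\in\mathcal K}\alpha_k\,\big((j+k)\times j'\big)(j\times k)\,\delta_{\ell+k}+\sum_{k\in\mathcal K'}\alpha_k\,\big(j\times(j'+k)\big)(j'\times k)\,\delta_{\ell+k}.
\]
Now insert $j\times j'=-\frac i2|\ell|^2$, $j\times k=\frac12(\ell\times k-i\ell\cdot k)$ and $j'\times k=\frac12(\ell\times k+i\ell\cdot k)$. The limit equals $-\frac14|\ell|^2v_+$. The complex conjugate of $\theta_\circ$ gives $v_-$ in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{prop:J}}

For $i=1,2$ put
\[
g_i(\ell)=\alpha_{e_i}(1+\ell_i)\delta_{\ell+e_i}-\alpha_{-e_i}(1-\ell_i)\delta_{\ell-e_i}.
\]
For type (I) we have $\frac12(v_++v_-)=\eps_1g_1(c)+\eps_2g_2(c)$. For type (II) we have $\frac12(v_++v_-)=\eps_2g_2(c-\eps_1e_1)$. So $\eta$ annihilates $g_1(c)$, $g_2(c)$ and $g_2(c\pm e_1)$.

The nodes of $J$ form two rows: the row of $c$ and one other, which we call the far row. Since $0<|c_2|\le\frac12$, the vectors $g_2$ above include non-zero multiples of every node in the far row. So $\eta$ vanishes on that row. For type (II), the vector $v_+-v_-$ is, modulo the far row, a non-zero multiple of $c_2\delta_c$. So $\eta(\delta_c)=0$.

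If $c_1\ne0$, then $g_1(c)$ is a non-zero multiple of the only remaining node. If $c_1=0$, let $n$ be one of the two outer nodes of the far row. Then $\eta(T\delta_n)=\lambda\eta(\delta_n)=0$. Modulo the far row, $T\delta_n$ is a non-zero multiple of the node $(n_1,c_2)$, so $\eta$ vanishes there as well. In both cases $\eta=0$, a contradiction. \qed

\section{Verifying non-exactness: the eight driving modes}\label{sec:0}

In this section we prove Proposition \ref{prop:0}. The pairs $(\theta,-\theta)$ are resonant at all times, so a different argument is needed.

By Lemma \ref{lem:lead}, $dE$ and $dZ$ belong to $U_0$. The horizontal covectors annihilating $\dot\gamma$ form a space of dimension seven. From \eqref{eq:eight} one checks that, modulo $dE$ and $dZ$, they are
\[
\eta=\frac2\mu(c_1\,dA_-+c_2\,dB_-)+\sum\eta_{\pm\pm}\,dC_{\pm\pm},
\]
where $c_1,\dots,c_5\in\Bbbk$ and
\[
\eta_{++}=c_3,\qquad\eta_{+-}=c_4+c_2t,\qquad\eta_{-+}=c_5-c_1t,\qquad\eta_{--}=\tfrac12(c_1+c_2)t^2-c_2t .
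\]
Suppose that such an $\eta\ne0$ lies in $U_0$, and normalize it by $\max\|c_i\|=1$. Define
\[
f=\bar\eta_{++}\,st+\bar\eta_{--},\qquad g=\bar\eta_{+-}\,s+\bar\eta_{-+}\,t .
\]
We will show that $g=0$ and that $f$ is constant. The first statement gives $\bar c_4=0$ and $\bar c_1=\bar c_5=-\bar c_2$. Then $f=(\bar c_3-\bar c_2)t-\bar c_3t^2$, so the second gives $\bar c_2=\bar c_3=0$. This contradicts the normalization, and proves the proposition.

\subsection{A scalar equation}

Let $(\theta,-\theta)$ be a distinct pair. Denote by $\xi_j$ and $\xi'_j$ the coefficients of the modes $j$ and $-j$, for $j$ a node of $\theta$. The bilinear form $R\eta$ in \eqref{eq:exact} has no finite poles. Write it as $\xi'^{\,\top}DM\xi$, with a polynomial matrix $M$. In these coordinates $T_{-\theta}=-\mathcal A^\top D$ and $K_{-\theta}=-(x-y)(2D_4-1)E_{14}$. Set
\[
a_0=(x-y)(D_4-D_1),\qquad b_0=(x+y-1)(D_3-D_2),\qquad\Gamma'=\tfrac12b_0b ,
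\]
and recall that $\Gamma=\frac12a_0a$. The components of $q(\xi,\xi')$ along $C_{++},C_{--},C_{+-},C_{-+}$ are
\[
a_0\xi_4\xi_1',\qquad a_0\xi_1\xi'_4,\qquad b_0\xi_2\xi_3',\qquad b_0\xi_3\xi_2' .
\]
Thus, with $T=T_\theta$ and $K=K_\theta$, equation \eqref{eq:exact} becomes
\begin{equation}\label{eq:M}
\dot M+\mu[M,T]+[M,K]+\Theta M+\mathcal Y=O(1/\mu),
\end{equation}
where
\[
\Theta=-\frac{a_0}{D_4}E_{41},\qquad
\mathcal Y=a_0\Big(\frac{\eta_{++}}{D_1}E_{14}+\frac{\eta_{--}}{D_4}E_{41}\Big)+b_0\Big(\frac{\eta_{+-}}{D_3}E_{32}+\frac{\eta_{-+}}{D_2}E_{23}\Big).
\]
The right side comes from the terms $dA_-$ and $dB_-$ in $\eta$.

Let $S=2T^2-\tau$, so that $S^2=\Delta$. Denote by $\tr_{14}$ and $\tr_{23}$ the traces over the two parity classes. By \eqref{eq:T2},
\begin{equation}\label{eq:traces}
\tr(S\Theta)=4\Gamma,\qquad\tr_{14}(S\bar{\mathcal Y})=-4\Gamma f,\qquad\tr_{23}(S\bar{\mathcal Y})=4\Gamma'g .
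\end{equation}

We claim that $\|M\|\le1$. Otherwise, normalize $M$ and reduce, obtaining $\bar M\ne0$ which commutes with $T$. Take the trace of \eqref{eq:M} against a spectral projection of $T$; this removes the commutator terms. The corresponding eigenvalue $m$ of $\bar M$ then solves $\dot m\pm\Gamma m/\sqrt\Delta=0$. It is a Laurent series in $t^{-1/2}$ and $2\Gamma/u\notin\Z$, so $m=0$. As $T$ has simple spectrum, $\bar M=0$, which proves the claim.

Again $\bar M$ commutes with $T$. Its parity preserving part is therefore $\phi+\psi S$. Here $\phi$ and $\psi$ are polynomials, because the entry $S_{14}=-2D_4a$ is a non-zero constant. Tracing \eqref{eq:M} against $1$ and $S$ and reducing, we find
\[
\dot\phi+\Gamma\psi=0,\qquad\Delta\dot\psi+\tfrac12\dot\Delta\psi+\Gamma\phi=\Phi,\qquad\Phi:=\Gamma f-\Gamma'g .
\]
Hence $(\Gamma^2-\mathcal D)\phi=\Gamma\Phi$, where $\mathcal D=\Delta\partial_t^2+\frac12\dot\Delta\partial_t$. This operator is triangular on polynomials, with eigenvalues $n^2u^2$. If $\Delta=u^2((t-t_1)^2-\varrho)$, its first three eigenfunctions are
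\[
1,\qquad t-t_1,\qquad(t-t_1)^2-\varrho/2 .
\]
Decompose $\Phi=\Phi_0+\Phi_1+\Phi_2$ accordingly. Since $\Gamma/u\notin\Z$,
\begin{equation}\label{eq:phi}
\phi=\sum_{n=0}^2\frac{\Gamma\Phi_n}{\Gamma^2-n^2u^2}.
\end{equation}

\subsection{The condition at the crossing}

At $t=t_*$, the matrix $T$ has a two dimensional kernel, with spectral projection $\Pi=\frac12(1-S/\tau)$. The matrix $\varsigma\Pi$ commutes with $T(t_*)$, so tracing \eqref{eq:M} against it gives one more condition. The terms containing derivatives are the same on the two parity classes, and they cancel. On the kernel, $\phi+\psi S=\phi-\tau\psi$. By \eqref{eq:traces}, what remains is
\[
\Gamma(\phi-\tau\psi)=\Gamma f+\Gamma'g\qquad\text{at }t=t_* .
\]
Inserting \eqref{eq:phi}, we obtain
\begin{equation}\label{eq:cross}
\Phi_0+\sum_{n=1}^2\frac{\Gamma\,(\Gamma\Phi_n+\tau\dot\Phi_n)}{\Gamma^2-n^2u^2}=\Gamma f+\Gamma'g\qquad\text{at }t=t_* .
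\end{equation}
The polynomials $f$ and $g$ do not depend on $\theta$, so this is a rational identity in $\theta$ of bounded degree. By Lemma \ref{lem:lattice}, for large $N$ it holds on all of $\C^2$. We evaluate it in two regimes.

First consider the curve $a=0$. As $x\to\infty$ with $y$ bounded, we have $a/x\to2y-1$ and $b-a\to1$. So the curve has a branch along which $x\to\infty$ and $y\to\frac12$. On this branch $\Gamma=0$, while $b\ne0$, $\Gamma'\ne0$, and $t_*$ is not constant. Write $D_2=\kappa\tx y$ and $D_3=-\kappa x\ty$, with $\kappa\neq0$. Then \eqref{eq:T2} gives
\[
\Delta=\kappa^2b^2(Ys-Xt)^2 .
\]
Thus $u\ne0$, $t_1=t_*$ and $\varrho=0$, so $\Phi_0=\Phi(t_*)=-\Gamma'g(t_*)$. Now \eqref{eq:cross} says that $2\Gamma'g(t_*)=0$. Hence $g=0$.

Next let $\theta\to\infty$ in a generic direction. By \eqref{eq:asymp}, $\Gamma$ has a non-zero limit, the sum in \eqref{eq:cross} tends to zero, $t_1\to\frac12$ and $\varrho\to\frac14$. Dividing by $\Gamma$, we see that $f\big(y^2/(x^2+y^2)\big)$ does not depend on the direction. Hence $f$ is constant. This completes the proof of Proposition \ref{prop:0}, and of Theorem \ref{thm:main}. \qed

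\appendix

\section{Recovering a block from its spectrum}\label{app:spec}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
Being invariant under the reflections, $\chi_\theta$ is a rational function of $(X,Y)$. It determines
\[
X/Y,\qquad dY^2,\qquad\tau_1:=\ty^2D_1D_2+y^2D_3D_4 .
\]
We show that these three functions generate $\C(X,Y)$. Then $(X,Y)\mapsto\chi_\theta$ is birational onto its image, which gives (a).

Restrict $\tau_1$ and $dY^2$ to a generic line $X=\beta Y$. At $Y=\infty$ they have poles of order one and two. Suppose that they do not generate $\C(Y)$. By L\"uroth's theorem they factor through a map $\mathbb P^1\to\mathbb P^1$ of degree greater than one, which must be unramified at infinity. So there is a finite point $Y_0$ at which both have poles, with orders in the ratio $1:2$.

If $Y_0\ne0$, then, as the line is generic, exactly one $D_j$ is infinite there. Both functions are affine in this $D_j$ with non-zero leading coefficient, so their poles have the same order. If $Y_0=0$, we may assume by reflection that $x,y\to0$. Then $D_4=O(y^{-2})$ and $D_2,D_3=O(y)$, so $dY^2\to0$. Both cases are contradictory.

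For (b), each edge class allows only finitely many polynomials $\chi_\theta$. The edge classes form two one-parameter families, so these polynomials lie in a constructible set of dimension at most one. The map $\theta\mapsto\chi_\theta$ is generically finite, so the preimage of this set lies on a curve.
\end{proof}

\section{A key lemma regarding submodules}\label{app:red}

\begin{proof}[Proof of Lemma \ref{lem:red}]
Let $n$ be the rank of $U$, and let $L=\mu L_1+L_0$ be the matrix of $\Lambda^nV_J^*$. Since $p$ has no zeros,
\begin{equation}\label{eq:pl}
\dot p=Lp+\varphi p
\end{equation}
for a polynomial $\varphi$. The space $\bar U$ is invariant under $T_J$.

It is also invariant under $\varsigma$. Indeed, the automorphism $\mu^\beta\mapsto e^{i\pi\beta}\mu^\beta$ of $\Bbbk$ commutes with reduction and takes $H$ to $\varsigma H\varsigma$. Composed with $\varsigma$, it preserves $\nabla$, and it preserves $q$ up to sign. So it preserves $U_J$.

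\emph{Step 1: the diagonalizable case.} Suppose that $J$ is interior with $d\ne0$ and $\Delta\not\equiv0$, or that $J$ is an edge class with $\lambda_y^2\not\equiv\lambda_{\ty}^2$. Then $T_J$ is diagonalizable over the algebraic closure of $\C(t)$. Its eigenspaces are lines, except for the kernel of an edge block, which is the sum of two lines of opposite parity. So $\bar U$ contains one of these lines, and we let $\eta$ span it.

Let $\Sigma$ consist of the zeros and singular points of $\eta$ and the points where two different eigenvalues of $L_1$ meet. It has bounded cardinality. By \eqref{eq:pl}, $\bar p$ is an eigenvector of $L_1$ with a polynomial eigenvalue $\lambda_0$. The corresponding spectral projection $\Pi$ is regular outside $\Sigma$, and
\[
\Pi\dot p=(\mu\lambda_0+\varphi)\Pi p+\Pi L_0p .
\]
Since $\|\Pi p\|=1$, the polynomial $\varphi_0=\mu\lambda_0+\varphi$ has norm at most one. Reducing and using $\Pi\bar p=\bar p$, we get
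\[
\dot{\bar p}=(\dot\Pi+\bar\varphi_0+\Pi L_0)\bar p .
\]
This linear equation is regular outside $\Sigma$, so $\bar p$ has no zeros there.

\emph{Step 2: finitely many classes.} In all other cases we show that $p$ has bounded degree. This suffices: we then take for $\eta$ an eigenvector of $T_J$ in $\bar U$, and add the zeros of $\bar p$ to $\Sigma$. For any one fixed class, $p\exp(-\int\varphi)$ is a formal solution of $\Lambda^nV_J^*$, so the degree of $p$ is bounded by (F2). We may therefore disregard any finite set of classes which is independent of $N$.

By \eqref{eq:edge}, this disposes of the remaining edge classes. If $J$ is interior with $d\ne0$ and $\Delta\equiv0$, then \eqref{eq:T2} gives $a=b=0$. These two curves have no common component. Indeed, along a branch at infinity with direction other than $(1,\pm i)$, we have $b-a\to1$. Along a branch with direction $(1,\pm i)$, all but at most one of the $D_j$ tend to $1$, so $a$ or $b$ is asymptotic to $2xy$. So there are finitely many such classes.

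\emph{Step 3: a node on the unit circle.} It remains to treat interior classes with $D_j=0$ for some node $j$. These are rational points on four circles. At the two points at infinity of such a circle, the other three $D_i$ tend to $1$. Let $u$ now denote the coefficient of $t$ in $\tau$. It is asymptotic to $y^2-x^2$ at those points, so we may assume $u\ne0$.

If $j\ne1$, then $H\delta_j=0$; let $V'$ be the quotient of $V_J$ by $\delta_j$. If $j=1$, then the covector $y\xi_2+x\xi_3$ is horizontal; let $V'$ be its kernel. In both cases $V'$ has rank three, and the other factor is trivial. On $V'$ the matrix $T_\infty$ has the distinct eigenvalues $0,\pm\sqrt u$. The computation of \eqref{eq:sigma} applies to the pair $\pm\sqrt u$. Taking the trace of $K-h/2$, we find that the formal solution without exponential factor has exponent $-\nu/u$ or $\frac12-\nu/u$.

If $j=4$, then $\nu/u=\frac12$. If $j\ne4$, then $\nu$ is asymptotic to a non-zero multiple of $xy(x-y)$, so $\nu/u$ has poles at both points at infinity. Parametrize the rational points of the circle by coprime integers $m_1,m_2$. Then $2\nu/u$ is a quotient of two fixed coprime integer forms, and the denominator is divisible by $m_1^2+m_2^2$. If $2\nu/u$ is an integer, then $m_1^2+m_2^2$ divides a fixed non-zero resultant. This happens for only finitely many classes, which we disregard.

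Thus the exponent is either bounded or not in $\frac12\Z$. By (F2), a polynomial solution of the equation of $V'$ or $V'^*$, with a forcing term of bounded degree, then has bounded degree. The same is clear for the trivial module. Finally, $\Lambda^nV_J^*$ is an extension, with polynomial coupling of degree at most one, of modules which are trivial, $V'$ or $V'^*$. None of their exponential factors is the exponential of a non-constant polynomial, so $\varphi=0$ in \eqref{eq:pl}. Applying the preceding observation to the quotient and then to the submodule shows that $p$ has bounded degree.
\end{proof}

\end{document}
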